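\documentclass[11pt, a4paper, reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
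\newcommand{\N}{\mathcal{N}}
\newcommand{\Fl}{\mathcal{B}}
\newcommand{\str}{\mathscr{O}}
\newcommand{\Db}{\mathfrak{Db}}
\newcommand{\cl}{\overline}
\newcommand{\red}{/\!\!/\!\!/}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\AV}{AV}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Hamiltonian reduction and branching laws]{Hamiltonian reduction and branching laws\\ in the coadjoint orbit method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Deformation quantization of coadjoint orbits produces algebraic objects, while branching laws concern continuous maps between group representations. We compare the two for complex reductive groups. For every irreducible representation and every reductive algebraic subgroup $H$, we prove that the quantum Hamiltonian reduction of the Harish-Chandra bimodule embeds, with dense image, into the Hausdorff $H$-coinvariants of the smooth representation. No sphericity, unitarity or temperedness is assumed. In particular, a continuous symmetry breaking operator exists exactly when an algebraic one does. We deduce versions of Kirillov's restriction rule in which multiplicities may be infinite.
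\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{History}

The orbit method makes two predictions (see \cite{Kirillov}). The first is that representations of a Lie group $G$ arise by quantizing coadjoint orbits. The second is that the restriction of such a representation to a subgroup $H$ is governed by the projection of the orbit to $\h^*$. In particular, $H$-invariant functionals should be described by the Hamiltonian reduction of the orbit.

For reductive groups, deformation quantization has led to much progress on the first prediction. Losev \cite{Losev1} quantized the orbits of complex groups and their covers, and this is the basis of the definition of unipotent representations in \cite{LMM}. Leung and Yu \cite{LY} treated real groups by quantizing the Lagrangian subvarieties $\OO\cap\mathfrak{k}^\perp$ of a nilpotent orbit $\OO$, where $\mathfrak{k}$ is a symmetric subalgebra. Their construction was developed further in \cite{LosevYu,Yu}, and Davis and Mason-Brown \cite{DM} proved unitarity and the expected formula for $K$-types.

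The second prediction meets a basic difficulty. These constructions yield Harish-Chandra modules, and the geometry of the orbit controls their algebraic coinvariants. Harmonic analysis on $G/H$ and the theory of periods require invariant functionals that are \emph{continuous} on the smooth representation. Continuity is automatic for the nilradical of a minimal parabolic subalgebra, by a theorem of Casselman (see \cite[\S\,11]{BK}), and for symmetric subgroups, by van den Ban and Delorme \cite{vdBD} and Brylinski and Delorme \cite{BD}. The same problem for real spherical subgroups is discussed in \cite{BK,AGKL}. In all these cases multiplicities are finite \cite{KO}.

Most reductive subgroups are not spherical. An example is the diagonal in $SL(n,\C)^3$ for $n\geq 3$, which governs tensor products. Automatic continuity then cannot be expected; for $H=\{1\}$ it is plainly false. What remains meaningful is the following question, which belongs to the comparison of algebraic and smooth branching laws in Kobayashi's program \cite{Kobayashi}.

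\begin{question}\label{q:main}
Let $H$ be a reductive subgroup of a reductive group $G$. If the Harish-Chandra module of an irreducible representation has a nonzero $H$-invariant functional, does it have a nonzero continuous one? Can every invariant functional be approximated by continuous ones?
\end{question}

\subsection{Summary of method}

We answer both parts affirmatively for complex groups. Let $G$ be a connected complex reductive group and let $H\subset G$ be any reductive algebraic subgroup. Choose a compact real form $G_c$ of $G$ such that $H_c=H\cap G_c$ is a compact real form of $H$. Let $V$ be a Casselman--Wallach representation of $G$ with an infinitesimal character, for instance an irreducible one. Its space $B$ of $G_c$-finite vectors is a bimodule over $\U=\U\g$. Put
\begin{equation}\label{eq:reductions}
B_H=(B/B\h)^H,\qquad V_H=V\big/\,\cl{\operatorname{span}}\{hv-v \mid h\in H,\ v\in V\}.
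\end{equation}
The first space is the quantum Hamiltonian reduction of $B$. Its full linear dual is the space of algebraic invariant functionals. The continuous dual of the second is $\Hom_H(V,\C)$. There is a natural map $B_H\to V_H$ with dense image (\S\,\ref{subsec:two}). Our main result is that quantization commutes with reduction in the following sense.

\begin{theorem}\label{thm:main}
The map $B_H\to V_H$ is injective. Equivalently, every algebraic $H$-invariant functional on $B$ agrees, on any prescribed finite dimensional subspace, with a continuous $H$-invariant functional on $V$.
\end{theorem}

The existence of periods and of symmetry breaking operators thus becomes a question of algebra, which can be studied through the geometry of orbits. If $V$ is irreducible, the left annihilator of $B$ is a primitive ideal, and its associated variety is the closure of a nilpotent orbit $\OO_V\subset\g^*$ \cite{Joseph}. We say that an irreducible $V$ is \emph{of class one} if it has a nonzero $G_c$-fixed vector. In that case $B=\U/I$ for a maximal ideal $I$.

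\begin{theorem}\label{thm:branching}
Let $G'\subset G$ be a connected reductive subgroup and let $p:\g^*\to\g'^*$ be the projection. Let $V$ and $V'$ be irreducible Casselman--Wallach representations of $G$ and $G'$, with bimodules $B$ and $B'$ taken for compatible compact forms.
\begin{enumerate}[(1)]
\item $\Hom_{G'}(V,V')\neq0$ if and only if there is a nonzero map $B\to B'$ of $\U\g'$-bimodules.
\item If $\Hom_{G'}(V,V')\neq0$, then $\OO_{V'}\subset p(\OO_V)$.
\item Suppose that $B=\U/I$ and $B'=\U\g'/I'$ are of class one. Then
\[ \Hom_{G'}(V,V')\neq0\iff I+\U I'\neq\U. \]
Both conditions hold if some point of $\OO_V\cap p^{-1}(\OO_{V'})$ has finite stabilizer in $G'$.
\end{enumerate}
\end{theorem}

Gourevitch and Sayag \cite{GS} proved necessary conditions of the type (2) under a sphericity assumption, for real groups as well. The closest sufficient conditions known to us are those of Nelson and Venkatesh \cite{NV}, which concern tempered representations of Gan--Gross--Prasad pairs in a semiclassical limit. For the representations which quantize nilpotent orbits we can also describe the size of the space of periods.

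\begin{theorem}\label{thm:orbit}
Let $\widetilde\OO$ be a finite connected $G$-equivariant cover of a nilpotent orbit and let $X=\Spec\C[\widetilde\OO]$. Let $\A$ be a filtered Hamiltonian quantization of $\C[X]$, and let $V$ be the globalization of the bimodule $\A$. Suppose that the zero fiber of the moment map $X\to\h^*$ has codimension $\dim H$. Then $V_H$ contains $\A_H$ as a dense subspace, and
\[ \gr\A_H\cong\C[X\red H]:=\bigl(\C[X]/\h\,\C[X]\bigr)^H. \]
In particular, $\Hom_H(V,\C)$ has dimension $\dim\C[X\red H]$ when this is finite, and is infinite dimensional otherwise.
\end{theorem}

The proof of Theorem \ref{thm:main} starts from the viewpoint of \cite{LY}, where modules are regarded as quantized Lagrangian subvarieties. For general $H$ the variety $\OO\cap\h^\perp$ is too large to be Lagrangian, and we use instead the Lagrangian subvarieties contained in it. Their quantum counterparts are holonomic $\U$-modules with an $\h$-fixed vector.

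The first step is algebraic: there are enough such modules to detect every element of $B_H$ (Proposition \ref{prop:enough}). We obtain them from exponentials and delta functions on a Bruhat cell by averaging over $H$. The second step is analytic: a left submodule of $B$ with holonomic quotient is closed for the topology induced from $V$ (Proposition \ref{prop:closed}). This rests on the theorem that holonomic systems on a complex manifold have enough distribution solutions. Our systems have irregular singularities, so we need the general form of that theorem, due to Sabbah and Mochizuki after Kashiwara.

Two of the ideas are borrowed. The averaging is the Bernstein functor of \cite{KV}. Integrating distribution solutions over a flag variety to obtain forms on $\U$-modules is the method of Schmid and Vilonen \cite{SV} and Davis and Vilonen \cite{DV}.

The analytic step uses the complex structure of $G$ in an essential way. We do not answer Question \ref{q:main} for other real groups, which are the subject of \cite{LY}. Also, the geometric conditions in (2) and (3) of Theorem \ref{thm:branching} leave a gap. Example \ref{ex:gap} shows that no condition on the orbits alone can close it.

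\subsection{Outline}

In \S\,\ref{sec:prelim} we collect what we need about globalizations and holonomic modules. The algebraic step is carried out in \S\,\ref{sec:alg} and the analytic step in \S\,\ref{sec:an}. They are combined in \S\,\ref{sec:proof} to prove Theorem \ref{thm:main}. In \S\,\ref{sec:orbit} we return to coadjoint orbits and prove Theorems \ref{thm:branching} and \ref{thm:orbit}.

\begin{notation}
We write $\tau$ for the antiholomorphic involution of $G$ with fixed group $G_c$; it preserves $H$. Haar measures on compact groups have mass one. For a character $\chi$ of the center of $\U$ we put $\U_\chi=\U/\U\ker\chi$. The antiautomorphism of $\U$ equal to $-1$ on $\g$ is $u\mapsto u^t$, and $\chi^t(z)=\chi(z^t)$. The nilpotent cone is $\N\subset\g^*$ and the flag variety is $\Fl$. Structure sheaves are denoted by $\str$, associated varieties by $\AV$, and the continuous dual of a Fr\'echet space $E$ by $E^*$.
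\end{notation}

\section{Preliminaries}\label{sec:prelim}

\subsection{Harish-Chandra bimodules and their globalizations}

By a \emph{smooth representation} we mean a smooth Fr\'echet representation of moderate growth of $G$, regarded as a real Lie group. Let $(\pi,E)$ be one. Splitting $d\pi(\xi)$ into its linear and antilinear parts in $\xi\in\g$ gives commuting left and right actions of $\U$, determined by
\begin{equation}\label{eq:bimodule}
d\pi(\xi)e=\xi e-e\,\tau(\xi).
\end{equation}
The left action on $E^*$ is given by $\langle u\eta,e\rangle=\langle\eta,u^te\rangle$.

A \emph{Harish-Chandra bimodule} is a finitely generated $\U$-bimodule whose adjoint action integrates to an algebraic action $\Ad$ of $G$. It is generated, on either side, by a finite dimensional $\Ad$-stable subspace. It has finite length if the center of $\U$ acts on the left by a character. We use the theorem of Casselman and Wallach in the following form.

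\begin{theorem}[{\cite{Casselman}, \cite[Ch.\,11]{Wallach}, \cite{BK}}]\label{thm:CW}
Let $B$ be a Harish-Chandra bimodule of finite length. There is a unique smooth representation $B^\infty$ whose bimodule of $G_c$-finite vectors is $B$. Moreover:
\begin{enumerate}[(a)]
\item every $G_c$-equivariant bimodule map from $B$ to a smooth representation $E$ extends to a continuous $G$-map $B^\infty\to E$;
\item for every Harish-Chandra sub-bimodule $B_0\subset B$ we have $(B/B_0)^\infty=B^\infty/\cl{B_0}$.
\end{enumerate}
\end{theorem}

The representations $B^\infty$ are the \emph{Casselman--Wallach representations}. We call a linear functional on $B$ \emph{continuous} if it extends continuously to $B^\infty$. By (b), a functional on a quotient of $B$ is continuous as soon as its pullback to $B$ is.

Let $F$ be a finite dimensional algebraic representation of $G$. We make $\U_\chi\otimes F$ a Harish-Chandra bimodule by
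\[ \xi(u\otimes f)=\xi u\otimes f,\qquad (u\otimes f)\xi=u\xi\otimes f-u\otimes\xi f. \]
By \eqref{eq:bimodule} and uniqueness, its globalization is $\U_\chi^\infty\otimes F$, where $g\in G$ acts on $F$ through $\tau(g)$. Hence a functional on $\U_\chi\otimes F$ is continuous if and only if its restriction to $\U_\chi\otimes f$ is continuous on $\U_\chi$ for every $f\in F$.

\begin{lemma}\label{lem:coefficient}
Let $E$ be a smooth representation, let $e\in E$ be $G_c$-finite, and let $\eta\in E^*$ be annihilated by $\ker\chi$. Then $u\mapsto\langle u\eta,e\rangle$ is a continuous functional on $\U_\chi$.
\end{lemma}

\begin{proof}
The closure $E_0$ of $(\ker\chi^t)E$ is $G$-stable, and $\eta$ factors through the smooth representation $E/E_0$. The span $F$ of $G_ce$ is a finite dimensional representation of $G_c$, which we extend to an algebraic representation of $G$. Then $u\otimes f\mapsto uf$ is a $G_c$-equivariant bimodule map $\U_{\chi^t}\otimes F\to E/E_0$. By Theorem \ref{thm:CW}(a), the functional $u\mapsto\langle\eta,ue\rangle$ is continuous on $\U_{\chi^t}$.

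Twisting a representation by $\tau$ exchanges the left and right actions of $\g$ and changes their signs, by \eqref{eq:bimodule}. So $u\mapsto u^t$ is a $G_c$-equivariant bimodule map from $\U_\chi$ to the $\tau$-twist of $\U_{\chi^t}^\infty$, and it too extends continuously. The lemma follows by composition.
\end{proof}

\subsection{The two reductions}\label{subsec:two}

Let $B$ be a Harish-Chandra bimodule of finite length and $V=B^\infty$. Let $\av:B\to B^H$ be the average over $\Ad(H_c)$, and put
\[ S=\h B+B\h+\operatorname{span}\{\Ad(k)b-b\mid k\in H_c,\ b\in B\}. \]
An \emph{algebraic $H$-invariant functional} is a functional on $B$ vanishing on $S$.

We have $b-\av(b)\in S$ for all $b$. Also $\av(S)\subset B\h$, because $B\h$ is $\Ad(H)$-stable, $\xi b=b\xi+[\xi,b]$, and $\av$ kills $[\h,B]$. It follows that $b\in S$ if and only if $\av(b)\in B\h$. Therefore $\av$ induces an isomorphism
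\[ B/S\cong(B/B\h)^H=B_H. \]
Since $\tau$ preserves $\h$, formula \eqref{eq:bimodule} shows that $d\pi(\h)B$ spans $\h B+B\h$. Thus $S$ maps to zero in $V_H$, and we obtain the map $B_H\to V_H$. Its image is dense because $B$ is dense in $V$. Conversely, a continuous functional which vanishes on $S$ is invariant under $H^\circ$ and $H_c$, hence under $H=H_cH^\circ$.

\subsection{Holonomic modules}

The following notion is taken from \cite{Losev2}.

\begin{definition}
A closed subvariety of $\N$ is \emph{isotropic} if its intersection with every nilpotent orbit is isotropic in that orbit. A left $\U$-module $M$ is \emph{holonomic} if it is finitely generated, it is annihilated by an ideal of finite codimension in the center, and $\AV(M)$ is isotropic.
\end{definition}

A subvariety of an isotropic subvariety is isotropic \cite[Prop.\,1.3.30]{CG}. So holonomic modules are closed under subquotients and extensions. Let $\mu:T^*\Fl\to\N$ be the Springer resolution. The next lemma is known (cf.\ \cite{Losev2}), and we include the short proof.

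\begin{lemma}\label{lem:springer}
Images and preimages under $\mu$ of closed isotropic subvarieties are isotropic.
\end{lemma}

\begin{proof}
Let $\OO$ be a nilpotent orbit and let $Z\subset\mu^{-1}(\OO)$ be irreducible and locally closed. By generic smoothness, it suffices to show that the symplectic form $\omega$ of $T^*\Fl$ agrees with $\mu^*\omega_\OO$, up to a conventional sign, on a dense open subset of $Z$.

Fix $x\in\OO$. The closure $Z'$ of $GZ$ in $\mu^{-1}(\OO)$ has the form $G\times_{G_x}Z_x'$ with $Z'_x$ projective. The smooth locus of $Z'$ is $G$-stable and dense, so it meets $Z$. At a smooth point $z$ over $x$ we have $T_zZ'=\g\cdot z+T_zZ'_x$. Since $\mu$ is a moment map, the two forms agree whenever one argument lies in $\g\cdot z$. The form $\mu^*\omega_\OO$ vanishes on $Z_x'$. So does $\omega$, because it is the differential of the Liouville form, and a holomorphic $1$-form on a projective resolution of $Z'_x$ is closed.
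\end{proof}

\subsection{Localization}\label{subsec:loc}

We recall some facts from \cite{BB1} and \cite[\S\S\,2.5, 3.2]{BB2}. For each weight $\lambda$ there is a $G$-equivariant sheaf $\D_\lambda$ of twisted differential operators on $\Fl$, with $\Gamma(\Fl,\D_\lambda)=\U_\chi$ for the corresponding $\chi$. Given $\chi$, one can choose $\lambda$ so that $\Gamma$ is exact on quasi-coherent left $\D_\lambda$-modules. Then $M\to\Gamma(\Fl,\D_\lambda\otimes_\U M)$ is bijective for every $\U_\chi$-module $M$. The same holds for right modules, with a possibly different choice of $\lambda$. We also use that holonomic algebraic $\D$-modules are preserved by inverse and direct images \cite[Ch.\,3]{HTT}.

\begin{lemma}\label{lem:loc}
\begin{enumerate}[(a)]
\item For any $\lambda$ and any holonomic $\D_\lambda$-module $\M$, the $\U$-modules $H^i(\Fl,\M)$ are holonomic.
\item Let $M$ be a holonomic $\U_\chi$-module. There are a smooth projective $G$-variety $Y$, a holonomic algebraic $\D_Y$-module $\M$, and an injective $\U$-linear map $M\to\Gamma(Y,\M)$.
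\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose a good filtration on $\M$. For the induced filtration, $\gr H^i(\Fl,\M)$ is a subquotient of $H^i(T^*\Fl,\gr\M)$. As $\mu$ is proper, the latter is a finitely generated $S\g$-module supported on the image of the characteristic variety of $\M$. Now apply Lemma \ref{lem:springer}.

(b) Choose $\lambda$ with $\Gamma$ exact on left modules, and put $\M_0=\D_\lambda\otimes_\U M$. Its characteristic variety lies in $\mu^{-1}(\AV(M))$, so it is holonomic by Lemma \ref{lem:springer}. Let $Q$ be a Borel subgroup with unipotent radical $Q_u$, and identify $Q/Q_u$ with $(\C^\times)^r$. The pullback of $\M_0$ to $G/Q_u$ is an untwisted holonomic $\D$-module, whose global sections contain $\Gamma(\Fl,\M_0)=M$. Take for $\M$ its direct image under the open embedding $G/Q_u\subset Y=G\times_Q(\mathbb{P}^1)^r$.
\end{proof}

\section{Quantized Lagrangians in the zero fiber of the moment map}\label{sec:alg}

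In this section $H$ is a connected reductive subgroup of $G$. Our goal is the following.

\subsection{Statement}

\begin{proposition}\label{prop:enough}
Let $B$ be a Harish-Chandra bimodule on which the center of $\U$ acts by a character on each side. Let $b\in B^H$ with $b\notin\h B$. Then there are a holonomic module $M_1$ and a surjective map of left $\U$-modules $c:B\to M_1$ such that $c(B\h)=0$ and $c(b)\neq0$.
\end{proposition}

We first show that holonomic left modules detect the elements of an arbitrary finitely generated right module. The group $H$ enters only in \S\,\ref{subsec:average}.

\subsection{Detecting elements of a right module}

\begin{lemma}\label{lem:weyl}
Let $W=\C\langle x_1,\dots,x_n,\partial_1,\dots,\partial_n\rangle$ be the Weyl algebra, let $R$ be a finitely generated right $W$-module, and let $0\neq r\in R$. There are a holonomic left $W$-module $L$ and $l\in L$ with $r\otimes l\neq0$ in $R\otimes_WL$.
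\end{lemma}

\begin{proof}
We first choose $t_i\in\{x_i,\partial_i\}$ so that no nonzero element of $P=\C[t_1,\dots,t_n]$ annihilates $r$. Suppose that $t_1,\dots,t_{i-1}$ have been chosen, put $\Bbbk=\C(t_1,\dots,t_{i-1})$, and suppose that $r$ is nonzero in $R\otimes_{\C[t_1,\dots,t_{i-1}]}\Bbbk$. This space is a right module over $\Bbbk\langle x_i,\partial_i\rangle$. If $r$ were annihilated by nonzero elements of both $\Bbbk[x_i]$ and $\Bbbk[\partial_i]$, it would generate a nonzero submodule of finite dimension over $\Bbbk$, as one sees from the Bernstein filtration. This contradicts $[\partial_i,x_i]=1$ on taking traces. So one of the two choices of $t_i$ continues the induction.

After a partial Fourier automorphism of $W$, which preserves holonomicity, we may assume that $P=\C[x_1,\dots,x_n]$. Give $R$ a good filtration for the order filtration of $W$. Then $\gr R$ is finitely generated over a polynomial ring over $P$. By generic freeness there is $0\neq f\in P$ such that $(\gr R)_f$ is free over $P_f$. Each graded piece is then projective, so the filtration on $R_f$ splits and $R_f$ is free over $P_f$.

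The element $r$ is nonzero in $R_f$. One of its coordinates is therefore nonzero at some maximal ideal $\m$ of $P$ with $f\notin\m$, and so $r\notin R\m$. Take $L=W/W\m$ and $l=1$. This module is holonomic, and $R\otimes_WL=R/R\m$.
\end{proof}

\begin{lemma}\label{lem:detect}
Let $R$ be a finitely generated right $\U_\chi$-module and let $0\neq r\in R$. There are a weight $\lambda$, a translate $\Omega\subset\Fl$ of the open Bruhat cell, a holonomic left $\D_\lambda(\Omega)$-module $L$ and $l\in L$ with $r\otimes l\neq0$ in $R\otimes_\U L$.
\end{lemma}

\begin{proof}
Choose $\lambda$ so that $R=\Gamma(\Fl,R\otimes_\U\D_\lambda)$. The translates of the open cell cover $\Fl$, so the section $r$ is nonzero on one of them, say $\Omega$. As $\Omega$ is an affine space, $\D_\lambda(\Omega)$ is a Weyl algebra and $r\otimes1\neq0$ in $R\otimes_\U\D_\lambda(\Omega)$. Apply Lemma \ref{lem:weyl} to this module.
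\end{proof}

\subsection{Averaging over the subgroup}\label{subsec:average}

Let $L$ be a holonomic $\D_\lambda(\Omega)$-module, regarded also as a $\U$-module. We view $\C[H]\otimes L$ as the space of regular functions $f:H\to L$. For $\xi\in\g$ and $\zeta\in\h$ put
\[ (\xi f)(h)=\bigl(\Ad(h^{-1})\xi\bigr)f(h),\qquad (\rho(\zeta)f)(h)=(\partial_\zeta f)(h)+\zeta f(h), \]
where $(\partial_\zeta f)(h)=\frac{d}{ds}\big|_{s=0}f(h\exp s\zeta)$. Since $\partial_\zeta(\Ad(h^{-1})\xi)=-[\zeta,\Ad(h^{-1})\xi]$, these two actions commute. Hence
\[ M=(\C[H]\otimes L)\big/\rho(\h)(\C[H]\otimes L) \]
is a $\U$-module.

\begin{lemma}\label{lem:average}
The module $M$ is holonomic. For $l\in L$, the class $m\in M$ of the constant function $l$ satisfies $\h m=0$.
\end{lemma}

\begin{proof}
Let $\LL$ be the direct image of $L$ under $\Omega\subset\Fl$. It is a holonomic $\D_\lambda$-module. Since $\D_\lambda$ is $G$-equivariant and the derivative of the $G$-action is given by commutators with the image of $\g$, the automorphism $(h,y)\mapsto(h,hy)$ of $H\times\Fl$ lifts to an automorphism of $\D_H\boxtimes\D_\lambda$. Transporting $\str_H\boxtimes\LL$ along it gives a holonomic module $\F$.

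As $H\times\Omega$ is affine, $\F$ has no higher cohomology and $\Gamma(\F)=\C[H]\otimes L$. Here $f$ stands for the section $h\mapsto h\cdot f(h)$. Consequently $\g$ acts as above, and the left invariant vector field $\zeta$ on $H$ acts by $\rho(\zeta)$.

The $\D$-module direct image of $\F$ under $H\times\Fl\to\Fl$ has holonomic cohomology sheaves; this is local on $\Fl$, so the twist is irrelevant. It is computed by the relative de Rham complex, so its hypercohomology is $H^\bullet(\h,\C[H]\otimes L)$ for the action $\rho$, up to a shift. By the hypercohomology spectral sequence and Lemma \ref{lem:loc}(a), these $\U$-modules are holonomic. The top one is $M$, because $\h$ is unimodular.

For the second assertion, let $\zeta_i$ be a basis of $\h$, let $\xi\in\h$, and write $\Ad(h^{-1})\xi=\sum_ia_i(h)\zeta_i$. Then $\sum_i(\partial_{\zeta_i}a_i)(h)=\tr_\h\ad(\Ad(h^{-1})\xi)=0$. Therefore $\xi$ sends the constant function $l$ to $\sum_i\rho(\zeta_i)(a_i\otimes l)$, which is zero in $M$.
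\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:enough}]
The right module $R=B/\h B$ is finitely generated and has a central character. Write $[a]$ for the class in $R$ of $a\in B$. Lemma \ref{lem:detect} provides $L$ and $l$ with $[b]\otimes l\neq0$ in $R\otimes_\U L$. Let $M$ and $m$ be as in Lemma \ref{lem:average}, and define
\[ c:B\to B\otimes_\U M,\qquad c(a)=a\otimes m. \]
This map is left $\U$-linear and kills $B\h$. If $F\subset B$ is a finite dimensional $\Ad$-stable subspace with $B=F\U$, then $B\otimes_\U M$ is a quotient of the tensor product module $F\otimes M$, whose associated variety is $\AV(M)$. It also has a central character, because $B$ has one on the left. So $M_1=c(B)$ is holonomic.

It remains to show that $c(b)\neq0$. For $a\in B$ and $f\in\C[H]\otimes L$, write $a^k=\Ad(k^{-1})a$ and put
\[ \Psi(a,f)=\int_{H_c}[a^k]\otimes f(k)\,dk\ \in\ R\otimes_\U L. \]
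The integrand takes its values in a finite dimensional space. We have $\Psi(a\xi,f)=\Psi(a,\xi f)$ for $\xi\in\g$, by the definition of $\xi f$. For $\zeta\in\h$, the integral over $H_c$ of $\partial_\zeta$ of a regular function is zero, and $\partial_\zeta a^k=a^k\zeta-\zeta a^k$. Integration by parts gives
\[ \Psi(a,\rho(\zeta)f)=\int_{H_c}\bigl[(\zeta a^k-a^k\zeta)+a^k\zeta\bigr]\otimes f(k)\,dk=\int_{H_c}[\zeta a^k]\otimes f(k)\,dk=0. \]
So $\Psi$ descends to a linear map $B\otimes_\U M\to R\otimes_\U L$. Since $b$ is $H$-invariant, this map sends $c(b)$ to $[b]\otimes l\neq0$.
\end{proof}

\section{From quantized Lagrangians to distributions}\label{sec:an}

\subsection{The conjugation functor}

Let $Y$ be a complex manifold, $\cl Y$ the conjugate manifold, and $\Db_Y$ the sheaf of distributions on $Y$. The sheaves $\D_Y$ and $\D_{\cl Y}$ act on $\Db_Y$, and the two actions commute. For an analytic $\D_Y$-module $\M$ put
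\[ C_Y\M=\mathcal{H}om_{\D_Y}(\M,\Db_Y). \]
We need two theorems about holonomic modules. The first is due to Kashiwara for regular singularities, and to Sabbah and Mochizuki in general.

\begin{theorem}[{\cite{Kashiwara}, \cite{Mochizuki}, \cite[Ch.\,12]{Sabbah}}]\label{thm:conj}
Let $\M$ be a holonomic $\D_Y$-module. Then $\mathcal{E}xt^i_{\D_Y}(\M,\Db_Y)=0$ for $i>0$, the $\D_{\cl Y}$-module $C_Y\M$ is holonomic, and $C_{\cl Y}C_Y\M\cong\M$.
\end{theorem}

\begin{theorem}[\cite{Malgrange}]\label{thm:malgrange}
A holonomic $\D$-module on a compact complex manifold has a globally defined good filtration. In particular, it is the union of its coherent $\str$-submodules.
\end{theorem}

\begin{lemma}\label{lem:solutions}
Let $Y$ be a smooth projective $G$-variety, let $\M$ be a holonomic algebraic $\D_Y$-module, and let $0\neq s\in\Gamma(Y,\M)$. There are a smooth representation $E$ of $G$ and a map of left $\U$-modules $\varphi:\Gamma(Y,\M)\to E^*$ with $\varphi(s)\neq0$.
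\end{lemma}

\begin{proof}
Pass to the analytic topology, in which $s$ remains nonzero, and let $\M'=\D_Ys$. By Theorem \ref{thm:conj} the sheaf $C_Y\M'$ is nonzero and $C_Y\M\to C_Y\M'$ is surjective. A nonzero local section of $C_Y\M'$ cannot kill the generator $s$. Hence evaluation at $s$ is a nonzero $\str_{\cl Y}$-linear map $C_Y\M\to\Db_Y$. By Theorem \ref{thm:malgrange}, it is nonzero on some coherent $\str_{\cl Y}$-submodule $\F\subset C_Y\M$.

Choose a $G$-linearized ample line bundle $\LL$ on $Y$. Its conjugate $\cl\LL$ is ample on $\cl Y$. After replacing $\LL$ by a power, $\F\otimes\cl\LL$ is generated by global sections. One of these is a $\D_Y$-linear map
\[ \varphi:\M\to\Db_Y\otimes_{\str_{\cl Y}}\cl\LL \]
with $\varphi(s)\neq0$.

The global sections of the target form the dual of the space $E$ of smooth densities on $Y$ with values in $\cl\LL^{-1}$. Since $Y$ is compact, each $C^k$-norm on $E$ defines a Banach representation of $G$, so $E$ has moderate growth. In local frames $G$ acts on $\cl\LL$ by antiholomorphic multipliers. Therefore the left action of $\g$ on $E^*$ is the action of holomorphic vector fields through $\D_Y$, and $\varphi$ is $\U$-linear.
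\end{proof}

\subsection{Closed left submodules}

\begin{proposition}\label{prop:closed}
Let $B$ be a Harish-Chandra bimodule on which the center of $\U$ acts on the left by a character $\chi$. Let $c:B\to M$ be a surjective map of left $\U$-modules with $M$ holonomic. If $c(b)\neq0$, there is a continuous functional $\ell$ on $B$ with $\ell(\ker c)=0$ and $\ell(b)\neq0$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:loc}(b) and Lemma \ref{lem:solutions}, there are a smooth representation $E$ and a $\U$-linear map $\varphi:M\to E^*$ with $\varphi(c(b))\neq0$. The $G_c$-finite vectors are dense in $E$, so there is one, say $e$, on which $\varphi(c(b))$ does not vanish. Put
\[ \ell(a)=\langle\varphi(c(a)),e\rangle,\qquad a\in B. \]
Only the continuity of $\ell$ needs proof. Choose a finite dimensional $\Ad$-stable subspace $F\subset B$ with $B=\U F$. Then $u\otimes f\mapsto uf$ is a surjective map of Harish-Chandra bimodules $\U_\chi\otimes F\to B$, and the pullback of $\ell$ is
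\[ u\otimes f\mapsto\langle u\,\varphi(c(f)),e\rangle. \]
For each fixed $f$ this is continuous in $u$ by Lemma \ref{lem:coefficient}, since $\ker\chi$ annihilates $\varphi(c(f))$. So the pullback is continuous, and so is $\ell$ by Theorem \ref{thm:CW}(b).
\end{proof}

\section{Quantization commutes with reduction}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:main}}

A nonzero element of $B_H$ is represented by some $b\in B^H$ outside the subspace $S$ of \S\,\ref{subsec:two}. In particular $b\notin\h B$. Proposition \ref{prop:enough}, applied to $H^\circ$, gives a map $c$ from $B$ onto a holonomic module with $c(B\h)=0$ and $c(b)\neq0$. Proposition \ref{prop:closed} then gives $\ell\in V^*$ with $\ell(B\h)=0$ and $\ell(b)\neq0$. Put
\[ \ell_0(v)=\int_{H_c}\ell(kv)\,dk,\qquad v\in V. \]
This is a continuous functional on $V$, and on $B$ it equals $\ell\circ\av$. Since $\av(S)\subset B\h$, it vanishes on $S$, so it is $H$-invariant. Finally $\ell_0(b)=\ell(b)\neq0$. Hence the image of $b$ in $V_H$ is nonzero.

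By the Hahn--Banach theorem, injectivity means that $\Hom_H(V,\C)$ separates the points of $B_H$. A space of functionals separates points exactly when it restricts onto the full dual of each finite dimensional subspace. This gives the second formulation. \qed

\begin{corollary}\label{cor:dimension}
If $B_H$ is finite dimensional, every algebraic $H$-invariant functional on $B$ is continuous, and $\dim\Hom_H(V,\C)=\dim B_H$. Otherwise $\Hom_H(V,\C)$ is infinite dimensional.
\end{corollary}

\subsection{Representations of class one}

For these the answer depends only on the annihilator.

\begin{corollary}\label{cor:ideal}
Let $V$ be of class one, with bimodule $\U/I$. Then $\Hom_H(V,\C)\neq0$ if and only if $I+\U\h\neq\U$.
\end{corollary}

\begin{proof}
The module $B/B\h=\U/(I+\U\h)$ is generated by the $H$-fixed vector $1$. So it is nonzero if and only if $B_H$ is.
\end{proof}

\section{Applications to the orbit method}\label{sec:orbit}

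\subsection{A necessary condition}

\begin{proposition}\label{prop:necessary}
If $V$ is irreducible and $\Hom_H(V,\C)\neq0$, then $\OO_V\cap\h^\perp\neq\varnothing$.
\end{proposition}

\begin{proof}
Let $I$ be the left annihilator of $B$. Since $B_H\neq0$, Proposition \ref{prop:enough} gives a nonzero holonomic quotient $M$ of $B/B\h$. Its annihilator $J$ contains $I$. If the inclusion were strict, $JB$ would be a nonzero sub-bimodule, so $JB=B$ and $M=JM=0$. Thus $J=I$, and Gabber's inequality \cite[Thm.\,9.11]{KL} gives
\[ \dim\AV(M)\geq\tfrac12\dim\OO_V. \]
For an $\Ad$-stable good filtration, the left and right actions of $S\g$ on $\gr B$ coincide. Hence $\AV(M)\subset\cl\OO_V\cap\h^\perp$. As $\AV(M)$ is isotropic, its part outside $\OO_V$ has dimension less than $\frac12\dim\OO_V$. So $\AV(M)$ meets $\OO_V$.
\end{proof}

\subsection{A sufficient condition}

We use a local form of a standard argument on Hamiltonian reduction.

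\begin{lemma}\label{lem:koszul}
Give a Harish-Chandra bimodule $B$ an $\Ad$-stable good filtration. Suppose that a basis of $\h$ is a regular sequence on the localization of $\gr B$ at a point $x\in\h^\perp$. Then the surjection $\gr B/\h\gr B\to\gr(B/B\h)$ is an isomorphism after localization at $x$.
\end{lemma}

\begin{proof}
The Chevalley--Eilenberg complex $B\otimes\bigwedge^\bullet\h$ for the right action of $\h$ is a filtered complex of left $\U$-modules. Its homology in degree zero is $B/B\h$, and its associated graded complex is the Koszul complex of $\gr B$. The resulting spectral sequence consists of $S\g$-modules. The differentials arriving in degree zero start from subquotients of the first Koszul homology, which vanishes at $x$. So they all vanish at $x$.
\end{proof}

\begin{proposition}\label{prop:sufficient}
Let $V$ be of class one. If some $x\in\OO_V\cap\h^\perp$ has finite stabilizer in $H$, then $\Hom_H(V,\C)\neq0$.
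\end{proposition}

\begin{proof}
The powers of the ideal of $\cl\OO_V$ give a finite $G$-stable filtration of $\gr B$. Its quotients restrict to equivariant coherent sheaves on $\OO_V$, hence to vector bundles. The projection $\OO_V\to\h^*$ is a submersion at $x$, because the stabilizer of $x$ in $\h$ is zero. So a basis of $\h$ is a regular sequence at $x$ on each nonzero quotient, and therefore on $\gr B$. By Lemma \ref{lem:koszul} and Nakayama's lemma, $B/B\h\neq0$. Now apply Corollary \ref{cor:ideal}.
\end{proof}

The orbit $Hx$ need not be closed, and there is no condition on the infinitesimal character.

\subsection{Proofs of Theorems \ref{thm:branching} and \ref{thm:orbit}}

\begin{proof}[Proof of Theorem \ref{thm:branching}]
Let $\widetilde V'$ be the contragredient Casselman--Wallach representation of $V'$, with bimodule $\widetilde B'$. We apply the preceding results to the irreducible representation $V\,\widehat\otimes\,\widetilde V'$ of $G\times G'$, with $H$ the diagonal copy of $G'$. Its orbit is $\OO_V\times\OO_{V'}$, since nilpotent orbits are stable under $-1$.

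Algebraic $H$-invariant functionals on $B\otimes\widetilde B'$ are the same as bimodule maps $B\to B'$, because $B'$ is the space of $G'_c$-finite vectors in the dual of $\widetilde B'$. Likewise
\[ \Hom_H(V\,\widehat\otimes\,\widetilde V',\C)=\Hom_{G'}(V,V'). \]
Indeed, a continuous invariant functional defines a $G'$-map from $V$ to the space $(\widetilde V')^*$ of distribution vectors of $V'$. By the Dixmier--Malliavin theorem, $V$ is spanned by convolutions with test functions on $G'$, so the image lies in $V'$. The resulting map is continuous by the closed graph theorem.

Part (1) now follows from Theorem \ref{thm:main}. We have $\h^\perp=\{(x,-p(x))\mid x\in\g^*\}$, so part (2) follows from Proposition \ref{prop:necessary} and the $G'$-invariance of $p(\OO_V)$.

In part (3), $\widetilde V'$ is of class one, with annihilator $I'^{\,t}$. Identify $\U(\g\oplus\g')/\U(\g\oplus\g')\h$ with $\U$. Then $\xi\in\g'$ acts by $u\mapsto-u\xi$, and the module in Corollary \ref{cor:ideal} becomes $\U/(I+\U I')$. This gives the equivalence. The stabilizer of $(x,-p(x))$ in $H$ is that of $x$ in $G'$, so the last assertion follows from Proposition \ref{prop:sufficient}.
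\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orbit}]
The quantum moment map $\U\to\A$ makes $\A$ a Harish-Chandra bimodule, since $X\to\g^*$ is finite. It has an infinitesimal character because $\A^G=\C$. The variety $X$ has symplectic singularities \cite{Losev1}, and is therefore Cohen--Macaulay. By the assumption on codimension, a basis of $\h$ is a regular sequence at every point of the zero fiber. Lemma \ref{lem:koszul} gives $\gr(\A/\A\h)=\C[X]/\h\,\C[X]$. Taking $H$-invariants is exact, so $\gr\A_H=\C[X\red H]$. The remaining assertions follow from Theorem \ref{thm:main} and Corollary \ref{cor:dimension}.
\end{proof}

\subsection{Examples}

\begin{example}
Let $V_1,\dots,V_k$ be representations of class one of $SL(n,\C)$, with arbitrary infinitesimal characters. We regard the orbits $\OO_{V_i}$ as conjugacy classes of nilpotent matrices. If there is a nonzero continuous invariant $k$-linear form on $V_1\times\dots\times V_k$, then by Proposition \ref{prop:necessary} the equation
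\[ x_1+\dots+x_k=0,\qquad x_i\in\OO_{V_i}, \]
has a solution. Conversely, if it has a solution without a common invariant subspace, then such a form exists by Proposition \ref{prop:sufficient}. The latter condition is the additive Deligne--Simpson problem, which Crawley-Boevey \cite{CB} solved in terms of roots of a star-shaped quiver.
\end{example}

\begin{example}\label{ex:gap}
Let $G'=G=SL(2,\C)$, and let $V$ and $V'$ be irreducible principal series of class one. Both orbits are the regular nilpotent orbit, whose points have one-dimensional stabilizers. Nevertheless $\Hom_{G'}(V,V')\neq0$ only when $V\cong V'$. So the condition in Theorem \ref{thm:branching}(2) is not sufficient, and the condition on stabilizers in (3) is not necessary. The criterion $I+\U I'\neq\U$ gives the correct answer $I=I'$.
\end{example}

\subsection{Speculations}

\begin{enumerate}[1.]
\item We expect Question \ref{q:main} to have a positive answer for all real reductive groups. The averaging in \S\,\ref{sec:alg} does not involve a real structure. What is missing is a substitute for Proposition \ref{prop:closed}, whose proof uses an antiholomorphic copy of $\g$ commuting with the holomorphic one.

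\item Lemma \ref{lem:weyl} offers a large choice of holonomic modules, and each choice produces invariant functionals. It would be interesting to organize them into families indexed by Lagrangian subvarieties of $X\red H$. This could lead to a geometric model of the Fr\'echet space $V_H$.
\end{enumerate}

\end{document}
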